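# Margulis's factor theorem beyond flag varieties: the measurable factors of lattice actions on Rⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all measurable factors of the linear action of an arbitrary lattice $\Gamma<\mathrm{SL}_n(\mathbb R)$ on $\mathbb R^n$, for $n\ge3$. The nontrivial factors are quotients by groups of scalars, tori, and tori modulo an involution. Nothing is assumed about the fibres or about invariant measures. The main tool is a Nikodym-type maximal inequality for lattice orbits which is uniform in the scale. For lattices satisfying a spectral condition, we also prove the factor theorem for all homogeneous spaces in a stable range. Finally, we show that it fails for every lattice when the stabilizer is a suitable one-parameter group.

## 1. Introduction

Let $\Gamma$ be a lattice in a simple Lie group $G$, and let $H<G$ be closed. A *$\Gamma$-factor* of $G/H$ is a measurable $\Gamma$-map $p:G/H\to Y$, where $Y$ is a standard Borel $\Gamma$-space carrying the image of the Haar measure class. We identify two factors if they define the same $\sigma$-algebra modulo null sets. The *$G$-factors* are the maps $G/H\to G/J$ with $J\supset H$ closed.

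### Previous results

Two kinds of classification are known.

* **Parabolic stabilizers.** Margulis [13] proved that if $G$ has higher rank and $H$ is parabolic, then every $\Gamma$-factor is a $G$-factor. This is the basis of his normal subgroup theorem. Its extensions, for example [2, 4, 11, 14], concern boundaries and actions built from them.
* **Relatively measure-preserving factors.** Shalom and Steger (see [7]) and Furman [7] classified the factors of $\mathbb R^n$, and of related spaces, whose fibres carry an equivariant family of probability measures. Bader, Furman, Gorodnik and Weiss [1] extended this to general algebraic $G/H$. For $\mathbb R^n$ these factors are just $\mathbb R^n$ and $\mathbb R^n/\pm1$.

Factors of finite-volume homogeneous actions, such as the action on a torus, can also be studied through Ratner's theorems; see [19].

This leaves the problem of classifying *all* factors when $H$ is not parabolic and $G/H$ has no finite invariant measure. To my knowledge it was open even for $\mathrm{SL}_n(\mathbb Z)$ acting on $\mathbb R^n$. The fibres of a general factor carry only measure classes, so there is no invariant measure to which Borel density or Ratner's theorem can be applied. The map $\mathbb R^n\to\mathbb R^n/\mathbb Z^n$ also shows that the answer must differ from Margulis's.

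### New results

From now on $G=\mathrm{SL}_n(\mathbb R)$ with $n\ge3$.

**Theorem A.** *Let $\Gamma<G$ be any lattice. Every $\Gamma$-factor of $\mathbb R^n$ is the natural map onto one of the following:*

1. *a point;*
2. *$(\mathbb R^n\setminus\{0\})/C$, where $C<\mathbb R^\times$ is a closed subgroup;*
3. *a torus $\mathbb R^n/\Lambda$, where $\Lambda$ is a $\Gamma$-invariant lattice in $\mathbb R^n$;*
4. *the quotient of such a torus by $x\mapsto q-x$, where $q$ is a $\Gamma$-fixed point of the torus.*

Cases 3 and 4 occur only if $\Gamma$ is conjugate in $\mathrm{GL}_n(\mathbb R)$ to a subgroup of $\mathrm{SL}_n(\mathbb Z)$. For all other lattices, including all cocompact ones, every $\Gamma$-invariant von Neumann subalgebra of $L^\infty(\mathbb R^n)$ is therefore $G$-invariant.

Another consequence holds for every lattice. The $\Gamma$-translates of any set of finite positive measure generate either all measurable sets or all symmetric ones.

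With more spectral information, the same strategy treats many spaces at once.

**Theorem B.** *Suppose that the tensor square of $L^2_0(G/\Gamma)$ is tempered. Let $k\ge1$ and $n\ge20k+10$, and let $H$ be any closed subgroup containing the standard block $\mathrm{SL}_{n-k}(\mathbb R)$. Then every $\Gamma$-factor of $G/H$ is a $G$-factor.*

*The spectral hypothesis holds for congruence subgroups of $\mathrm{SL}_1(\mathcal D)$, where $\mathcal D$ is a central division algebra over $\mathbb Q$ of prime degree $n$.*

This covers spaces of $k$-frames and the symmetric spaces $\mathrm{SL}_n/\mathrm S(\mathrm{GL}_k\times\mathrm{GL}_{n-k})$. Higher rank and noncompactness of $H$ alone are not enough:

**Proposition C.** *Let $A=\{\mathrm{diag}(e^{t/2},e^{-t/2},1,\dots,1)\}$. For every lattice $\Gamma<G$, the space $G/A$ has continuum many $\Gamma$-factors that are not $G$-factors.*

Intermediate cases, such as a maximal unipotent $H$, are not settled here.

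### Method

Suppose $p(v)=p(w)$. We would like to pass to the closure of the orbit $\Gamma(v,w)$, which Ratner's theory describes. Since $p$ is only measurable, we need $\gamma v$ and $\gamma w$ to lie simultaneously in a Lusin set for $p$. Pairs with $p(v)=p(w)$ usually form a null set. We therefore need a statement valid for almost every $v$ and **every** plane through $v$.

Put $\kappa=(n-1)(n-2)$ and $Q_j=\{v\in\mathbb R^n:1/j\le|v|\le j\}$ for $j\ge2$. Matrix norms are operator norms. For a Borel set $E\subset Q_j$ and $v\in Q_j$, define
$$
\mathcal M^j_TE(v)=T^{-\kappa}\max_{\Pi\ni v}\#\{\gamma\in\Gamma:\ \|\gamma\|\le jT,\ \ \|\gamma|_\Pi\|\le j,\ \ \gamma v\in E\},
$$
where $\Pi$ runs over two-dimensional subspaces. This function is Borel, since only finitely many $\gamma$ occur and the Grassmannian is compact. Write $\omega(\delta)=\delta^{1/2}\log(2+1/\delta)$, with $\omega(0)=0$.

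**Theorem D.** *For all $T\ge1$ and all Borel $E\subset Q_j$,*
$$\|\mathcal M_T^jE\|_{L^2(Q_j)}\le C(\Gamma,j)\,\omega(|E|).$$

It is essential that the bound does not depend on $T$: a loss of $\log T$ would defeat our application. In the proof, the number of distinguishable planes exactly balances the available spectral decay.

## 2. Ball averages

Let $X=G/\Gamma$, with its invariant probability measure, and let $d=n-1$, so that $\kappa=d(d-1)$. In Sections 2 and 3, $H$ is the stabilizer of $e_1$. Its elements are
$$
M\,u(b)=\begin{pmatrix}1&b\\0&M\end{pmatrix},\qquad M\in\mathrm{SL}_d(\mathbb R),\ b\in\mathbb R^d .
$$
It is unimodular, with Haar measure $dM\,db$. Put $K=\mathrm{SO}(d)$ and
$$
\mathcal A_\rho f(x)=\rho^{-\kappa}\int_{\|M\|\le\rho}f(Mx)\,dM .
$$

**Lemma 1.** *Let $f:X\to[0,1]$ be $K$-invariant with $\int f=\delta>0$, and let $\rho\ge2$. Then $\mathcal A_\rho f\le C\delta+R$ for a function $R\ge0$ with*
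$$\|R\|_2\le C\rho^{-d/2}\omega(\delta).$$
*The constant $C$ depends only on $d$.*

*Proof.* Let $\pi$ be the representation on $L^2_0(X)$, and put $f_0=f-\delta$, so that $\|f_0\|_2\le\delta^{1/2}$.

We start with a classical majorization argument going back to Herz and Howe (cf. [9, Ch. V]). By Moore's theorem, $u(\mathbb R^d)$ has no invariant vectors in $\pi$. Its spectral measure therefore projects to a projection-valued measure $\mathsf P$ on $S^{d-1}$, with $\pi(M)\mathsf P(B)\pi(M)^{-1}=\mathsf P(MB)$.

For a $K$-invariant unit vector $\phi$, the measure $B\mapsto\|\mathsf P(B)\phi\|^2$ is the uniform probability measure $\sigma$. So for two such vectors and any finite partition $(B_i)$ of the sphere,
$$|\langle\pi(M)\phi,\phi'\rangle|\le\sum_i\sigma(B_i)^{1/2}\sigma(MB_i)^{1/2}.$$
The Jacobian of $M$ on the sphere is $|M\xi|^{-d}$. Refining the partition gives
$$
|\langle\pi(M)\phi,\phi'\rangle|\le\int_{S^{d-1}}|M\xi|^{-d/2}\,d\sigma(\xi).\tag{1}
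$$

*Case $d\ge3$.* Let $y_1,\dots,y_d$ be the columns of $M$. Haar measure is Lebesgue measure in $y_1,\dots,y_{d-1}$, times area on the hyperplane $\{y_d:\det M=1\}$, divided by $|y_1\wedge\dots\wedge y_{d-1}|$.

On $\{\|M\|\le\rho\}$ the area is $O(\rho^{d-1})$. The denominator is the product of the distances from $y_i$ to the span of the preceding columns, for $i\le d-1$. Each of these spans has codimension at least $2$. Integrating successively gives, for $0\le\alpha<d-1$,
$$
\int_{\|M\|\le\rho}|Me_1|^{-\alpha}dM\ll\rho^{(d-1)^2}\int_{|y|\le\rho}|y|^{-1-\alpha}dy\ll\rho^{\kappa-\alpha}.
$$
Taking $\alpha=0$ gives $\mathcal A_\rho1\ll1$. Now take $\alpha=d/2$ and use (1). Since $\mathcal A_\rho f_0$ is $K$-invariant, we get $\|\mathcal A_\rho f_0\|_2\ll\rho^{-d/2}\|f_0\|_2$. Put $R=|\mathcal A_\rho f_0|$.

*Case $d=2$.* Here the preceding calculation loses a factor $\log\rho$. We remove the loss using the hyperbolic wave kernel and the bound $f\le1$.

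Let $S_s$ be the operator averaging over $\{M:2\log\|M\|=s\}$. In the coordinate $s$, Haar measure is proportional to $\sinh s\,ds$. The restriction of $\pi$ to $\mathrm{SL}_2(\mathbb R)$ is tempered, because $u(\mathbb R^2)$ has no invariant vectors [9, §V.3.3]. Hence, on $K$-invariant vectors of $\pi$, the operators $S_s$ are simultaneously diagonalized by the spherical functions
$$
\varphi_\lambda(s)=\frac{\sqrt2}{\pi}\int_0^s\frac{\cos\lambda t}{\sqrt{\cosh s-\cosh t}}\,dt,\qquad\lambda\in\mathbb R .
$$
Define positivity-preserving operators
$$
W_r=\frac1{\sqrt2}\int_0^r\frac{\sinh s}{\sqrt{\cosh r-\cosh s}}\,S_s\,ds .
$$
Then $W_r1=2\sinh(r/2)$. By Fubini and the identity $\int_a^b((b-z)(z-a))^{-1/2}dz=\pi$, the multiplier of $W_r$ is $\int_0^r\cos\lambda t\,dt$. Therefore
$$\|(W_r-W_{r-t})f_0\|_2\le t\|f_0\|_2\qquad(0\le t\le r).\tag{2}$$

Take $r=2\log\rho$ and $t=\min(r,2\log(1/\delta))$. Since $\cosh r\le\rho^2$, we have $\mathcal A_\rho f\ll\rho^{-1}W_rf$. Write
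$$W_rf=W_{r-t}f+\delta\,(W_r-W_{r-t})1+(W_r-W_{r-t})f_0 .$$
The first term vanishes if $t=r$, and otherwise is at most $e^{(r-t)/2}=\rho\delta$. The second is at most $\rho\delta$. By (2), the third has $L^2$ norm $O(\omega(\delta))$. Dividing by $\rho$ proves the lemma. ∎

## 3. Proof of Theorem D

Constants in this section depend only on $\Gamma$ and $j$. We may assume $|E|>0$.

**Transfer to $X$.** Choose a bounded Borel map $\varsigma:Q_j\to G$ with $\varsigma(v)v=e_1$. Choose a compact identity neighbourhood $B\subset H$ with $KB=B$. In the coordinates $g=h\varsigma(v)$, Haar measure on $G$ is proportional to $dh\,dv$. Define
$$
f(g\Gamma)=C_0^{-1}\sum_{\gamma\in\Gamma}1_{B\varsigma(E)}(g\gamma^{-1}).
$$
Since $B\varsigma(Q_j)$ is bounded, we can choose $C_0$, independently of $E$, so that $f\le1$. The function $f$ is $K$-invariant, and $\delta=\int f\asymp|E|$.

Let $\Theta$ be a $1/T$-net in the unit sphere of $e_1^\perp$, with $\#\Theta\ll T^{d-1}$. For a large constant $C_1$ and $\theta\in\Theta$, put
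$$\mathcal B_\theta=\{h\in H:\|h\|\le C_1T,\ |h\theta|\le C_1\}.$$

Let $g\in B\varsigma(v)$ and let $\Pi\ni v$ be a plane. Then $g\Pi$ is spanned by $e_1$ and a unit vector within $1/T$ of some $\theta\in\Theta$. Suppose $\gamma$ is counted in $\mathcal M_T^jE(v)$ for this $\Pi$. Then the set $B\varsigma(\gamma v)\gamma g^{-1}$ lies in $\mathcal B_\theta$, and each of its elements $h$ satisfies $hg\gamma^{-1}\in B\varsigma(E)$. Summing over $\gamma$ gives
$$
\mathcal M^j_TE(v)\ll\Psi(g\Gamma),\qquad\text{where}\quad\Psi(x)=\max_{\theta\in\Theta}\,T^{-\kappa}\int_{\mathcal B_\theta}f(hx)\,dh .
$$
The map $B\varsigma(Q_j)\to X$ has bounded multiplicity. So it suffices to prove $\|\Psi\|_2\ll\omega(\delta)$.

**Each $\mathcal B_\theta$ lies in a translate of a ball.** Put $\rho_0=T^{(d-1)/d}$ and $\rho=2C_1\rho_0$. Let $c_\theta$ fix $e_1$, multiply $\theta$ by $\rho_0$, and multiply $\{e_1,\theta\}^\perp$ by $\rho_0/T$. Its determinant is $1$, so $c_\theta\in H$.

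For $h\in\mathcal B_\theta$, the restriction of $hc_\theta$ to $e_1^\perp$ has norm at most $\rho$. Thus $hc_\theta=Mu(b)$ with $\|M\|\le\rho$ and $|b|\le\rho$. Since $\rho^{\kappa+d}\asymp T^\kappa$, Lemma 1 gives
$$
T^{-\kappa}\int_{\mathcal B_\theta}f(hx)\,dh\ll\rho^{-d}\int_{|b|\le\rho}\mathcal A_\rho f\big(u(b)c_\theta^{-1}x\big)\,db\ll\delta+R_\theta(x).
$$
Here $R_\theta$ is an average of translates of $R$, so $\|R_\theta\|_2^2\ll\rho^{-d}\omega(\delta)^2$. Finally $\#\Theta\ll T^{d-1}\asymp\rho^d$, and hence
$$
\big\|\max_\theta R_\theta\big\|_2^2\le\sum_\theta\|R_\theta\|_2^2\ll\omega(\delta)^2 .\qquad∎
$$

## 4. The stabilizer of two vectors

Let $m=n-2$ and $P=\mathrm{span}(e_1,e_2)$. The pointwise stabilizer of $P$ is
$$
L=\left\{\begin{pmatrix}I_2&B\\0&C\end{pmatrix}:C\in\mathrm{SL}_m(\mathbb R)\right\}.
$$
Let $N=I+\mathfrak n$ be its upper unitriangular subgroup. We use the random element
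$$l_T=(I+Z)k\in L,$$
where $Z$ is uniform in the Euclidean ball of radius $T$ in $\mathfrak n$, and $k$ is independent and uniform in $\mathrm{SO}(m)$.

**Lemma 2.** *For large $T$ there are events $\mathcal G_T$ of probability at least $3/4$ such that, for every compact $\Omega\subset G$,*
$$\sup_{h\in G}\ \mathbb P(\mathcal G_T\text{ and }l_T\in\Omega h)\ll_\Omega T^{-\kappa}.$$

*Proof.* The blocks of $l_T$ are $B=Z_1k$ and $C=(I+Z_2)k$, where $Z_1,Z_2$ are the blocks of $Z$. Let $\mathcal G_T$ be the event $\|C^{-1}\|\ge\varepsilon T^{m-1}$. The top right entry of $(I+Z_2)^{-1}$ is a polynomial of degree $m-1$. Its leading term is, up to sign, the product of the superdiagonal entries of $Z_2$. So $\mathbb P(\mathcal G_T)\ge3/4$ for a small fixed $\varepsilon$ and all large $T$.

If the event in the lemma is nonempty, fix an outcome in it, with blocks $B_0,C_0$. Every other such outcome has
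$$B=B_0+B'C_0,\qquad C=C'C_0,$$
where $B'$, $C'$ and $C'^{-1}$ are bounded in terms of $\Omega$. For an upper bound we may, at the cost of a constant, take $Z_1$ and $Z_2$ independent and uniform in their balls of radius $T$.

Since $\det C_0=1$, the first condition confines $B$ to a set of bounded volume. Given $k$ and $Z_2$, it has probability $O(T^{-2m})$. This finishes the case $m=1$.

Let $m\ge2$. The $m-1$ largest singular values of $C_0$ are $O(T)$, and their product is $\|C_0^{-1}\|\ge\varepsilon T^{m-1}$. So all of them are comparable to $T$. It follows that $C^{-1}=C_0^{-1}C'^{-1}$ maps the unit ball into the $O(1/T)$-neighbourhood of a fixed line.

Given $Z_2$ satisfying $\mathcal G_T$, choose a unit vector $y$ with $|(I+Z_2)^{-1}y|\ge\varepsilon T^{m-1}$. The direction of $C^{-1}y=k^{-1}(I+Z_2)^{-1}y$ is uniformly distributed, and it must be within $O(T^{-m})$ of that line. This has probability $O(T^{-m(m-1)})$. Since $2m+m(m-1)=\kappa$, the lemma follows. ∎

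We use the following form of the theorems of Ratner [15, 16] and Shah [17, Theorem 1.1].

> There is a countable family $\mathcal F$ of closed connected subgroups $F<G$, each meeting $\Gamma$ in a lattice of $F$, with the following property. For every connected unipotent $U<G$, the closure of $U\Gamma/\Gamma$ is $F\Gamma/\Gamma$ for some $F\in\mathcal F$ containing $U$. The group $U$ is ergodic for the $F$-invariant probability measure $\nu_F$ on this orbit. If $\vartheta:\mathbb R^r\to U$ is a polynomial bijection with $\vartheta(0)=I$, and $z$ is uniform in the ball of radius $T$ about $0$, then the law of $\vartheta(z)\Gamma$ converges to $\nu_F$ as $T\to\infty$.

**Lemma 3.** *For every $g\in G$ there is $F\in\mathcal F$ containing $g^{-1}Lg$ such that $g_*\nu_F$ is $L$-ergodic and the law of $l_Tg\Gamma$ converges to $g_*\nu_F$.*

*Proof.* For $k\in\mathrm{SO}(m)$, let $F_k\in\mathcal F$ correspond to $U_k=g^{-1}k^{-1}Nkg$. For each $F\in\mathcal F$, the set $\{k:U_k\subset F\}$ is defined by polynomial equations, as one sees on Lie algebras. It is therefore null or all of $\mathrm{SO}(m)$. In the second case $F\supset g^{-1}Lg$, because the groups $k^{-1}Nk$ generate $L$.

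By countability, $F_k\supset g^{-1}Lg$ for almost every $k$. For such $k$, the orbit $F_k\Gamma/\Gamma$ is the closure of $g^{-1}Lg\Gamma/\Gamma$, so $F_k=F$ does not depend on $k$. Conditionally on such a $k$, the law of $l_Tg\Gamma$ converges to $(kg)_*\nu_F=g_*\nu_F$. Now integrate over $k$. Ergodicity under $L$ follows from ergodicity under $U_k$. ∎

**Lemma 4.** *Let $S<G$ be closed, connected and unimodular, with $S\supset L$. Then $S=G$, or $S=\mathrm{Stab}(u)$ for some nonzero $u\in P$, or $P$ is the unique $S$-invariant plane.*

*Proof.* The Lie algebra $\mathfrak l$ is the kernel of the restriction map $\mathfrak{sl}_n\to\mathrm{Hom}(P,\mathbb R^n)$. Let $\mathcal T$ be the image of $\mathfrak s$ under this map. Let $J\subset P^*$ be spanned by the forms $\phi\circ A|_P$, where $A\in\mathfrak s$ and $\phi\in(\mathbb R^n)^*$ vanishes on $P$.

For $E\in\mathfrak l$ we have $[E,A]|_P=EA|_P$, so $\mathfrak l\,\mathcal T\subset\mathcal T$. This has two consequences:

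* taking $E=y\otimes\phi$ with $y\in P$ gives $\mathcal T\supset P\otimes J$;
* since $\mathfrak{sl}_m$ and $I$ span all $m\times m$ matrices, the image of $\mathcal T$ modulo $P$ is $(\mathbb R^n/P)\otimes J$.

If $J=P^*$, then $\mathcal T$ is everything and $S=G$.

If $J=0$, then $S$ preserves $P$. No other plane is invariant, because an $L$-invariant subspace not contained in $P$ contains $P$.

Suppose $\dim J=1$. Take a basis $u,u'$ of $P$ with $J(u)=0$. Then $\mathfrak su\subset P$. For $A\in\mathfrak s$, let $\beta(A)$ be the $u'$-coordinate of $Au$, and let $\tau(A)=Au'\bmod P$. The map $\tau$ is onto $\mathbb R^n/P$. The condition $[A_1,A_2]u\in P$ says that
$$\beta(A_2)\tau(A_1)=\beta(A_1)\tau(A_2).\tag{3}$$

Since $\mathcal T\supset P\otimes J$, there is $A_0\in\mathfrak s$ with $A_0u=0$ and $A_0u'=u'$. After adding an element of $\mathfrak l$, it acts on $\mathbb R^n/P$ as the scalar $-1/m$. Then
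$$[A_0,A]u=\beta(A)u',\qquad\tau([A_0,A])=-(1+1/m)\tau(A).\tag{4}$$
Applying (3) to $A$ and $[A_0,A]$ gives $\beta(A)\tau(A)=0$ for all $A$. Both maps are linear and $\tau\ne0$, so $\beta=0$. Thus $S$ preserves $\mathbb Ru$.

By (4), the elements of $\mathfrak s$ that kill $u$ still surject under $\tau$. Hence $\mathcal T\supset\mathbb R^n\otimes J$, that is, $S\supset\mathrm{Stab}(u)$. The connected stabilizer of the line $\mathbb Ru$ has dimension one larger and is not unimodular. So $S=\mathrm{Stab}(u)$. ∎

## 5. Proof of Theorem A

Let $p:\mathbb R^n\to Y$ be a $\Gamma$-factor. We may assume that $Y\subset[0,1]$, and that $p$ is Borel and strictly equivariant on a $\Gamma$-invariant conull Borel set $V_0$.

Let $D$ be the group of maps $\alpha(v)=cv+q$, with $c\in\mathbb R^\times$ and $q\in\mathbb R^n$, such that $p\circ\alpha=p$ almost everywhere. It is closed, because $\alpha\mapsto p\circ\alpha$ is continuous into $L^1_{\rm loc}$. It is normalized by $\Gamma$. We shall find a conull set $V_1$ such that
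$$v,w\in V_1,\quad p(v)=p(w)\quad\Longrightarrow\quad w\in Dv.\tag{5}$$

### Step 1. The conull set

By Lusin's theorem there are increasing compact sets $K_i\subset V_0$, with conull union, on each of which $p$ is continuous. Put
$$b_T^{ij}=\mathcal M_T^j(Q_j\setminus K_i).$$
By Theorem D, $\sup_T\|b^{ij}_T\|_2$ is finite, and for each $j$ it tends to $0$ as $i\to\infty$.

Choose a sequence $T\to\infty$ along which every $b_T^{ij}$ converges weakly, say to $b^{ij}$. Apply Mazur's lemma in a weighted Hilbert sum over $(i,j)$, and pass to a subsequence. This gives finitely supported probability measures $\lambda_r$ on $[r,\infty)$ such that, for all $i,j$ and almost every $v\in Q_j$,
$$\lim_{r\to\infty}\int b_T^{ij}(v)\,d\lambda_r(T)=b^{ij}(v).\tag{6}$$
The functions $b^{ij}$ decrease with $i$, and their norms tend to zero. Hence, almost everywhere,
$$\lim_{i\to\infty}b^{ij}(v)=0.\tag{7}$$

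Start with the set of nonzero $v\in V_0$ that satisfy (6) and (7) whenever $v\in Q_j$. For each $F\in\mathcal F$ having a unique invariant plane, remove that plane. For each $F\in\mathcal F$ of the form $\mathrm{Stab}(q)$ with $q\neq0$, remove $\mathbb Rq$. The remaining set $V_1$ is conull, since $n\ge3$ and $\mathcal F$ is countable.

### Step 2. Passing to the orbit closure

Let $v,w\in V_1$ with $p(v)=p(w)$. Choose $g\in G$ such that $u_1=gv$ and $u_2=gw$ lie in $P$, and put $\Pi=g^{-1}P$. Let $F$ be given by Lemma 3, and put $\nu=g_*\nu_F$. We claim that
$$p(hv)=p(hw)\qquad\text{for Haar-almost every }h\in F.\tag{8}$$

Choose a compact $\Omega\subset G$ such that the interior of its image in $X$ has $\nu$-measure greater than $3/4$. For large $T$, with probability at least $1/2$, the event $\mathcal G_T$ holds and
$$l_Tg=z\gamma\qquad\text{for some }z\in\Omega,\ \gamma\in\Gamma.\tag{9}$$
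Since $l_T$ fixes $P$ pointwise, (9) implies
$$\gamma|_\Pi=z^{-1}g|_\Pi,\qquad\gamma v=z^{-1}u_1,\qquad\gamma w=z^{-1}u_2.$$
So there is $j$, independent of $T$, such that $v,w\in Q_j$ and every $\gamma$ in (9) satisfies
$$\|\gamma\|\le jT,\qquad\|\gamma|_\Pi\|\le j,\qquad\gamma v,\gamma w\in Q_j.$$

By Lemma 2, a given $\gamma$ occurs in (9), together with $\mathcal G_T$, with probability at most $CT^{-\kappa}$. Thus the probability that this happens for some $\gamma$ with $\gamma v\notin K_i$ is at most $Cb_T^{ij}(v)$. The same holds for $w$.

Consider the set
$$
\mathcal C_i=\{z\Gamma:\ z\in\Omega,\ \ z^{-1}u_1,z^{-1}u_2\in K_i,\ \ p(z^{-1}u_1)=p(z^{-1}u_2)\}.
$$
It is compact, because $p$ is continuous on $K_i$. Since $p(\gamma v)=p(\gamma w)$ for all $\gamma$, we have shown that
$$\mathbb P(l_Tg\Gamma\in\mathcal C_i)\ge\tfrac12-Cb_T^{ij}(v)-Cb_T^{ij}(w).$$
Average against $\lambda_r$ and let $r\to\infty$. As $\mathcal C_i$ is closed, Lemma 3 and (6) give
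$$\nu(\mathcal C_i)\ge\tfrac12-Cb^{ij}(v)-Cb^{ij}(w).$$
By (7), this is positive for large $i$.

Now $\mathcal C_i$ is contained in the $L$-invariant Borel set
$$\{z\Gamma:\ z^{-1}u_1,z^{-1}u_2\in V_0,\ \ p(z^{-1}u_1)=p(z^{-1}u_2)\}.$$
The condition defining this set does not depend on the representative $z$. By ergodicity the set is $\nu$-conull. Writing $z=gh^{-1}$ with $h\in F$ proves (8).

### Step 3. Proof of (5)

The group $F$ has a lattice, so it is unimodular. Apply Lemma 4 to $gFg^{-1}$. The third alternative is excluded because $v\in\Pi\cap V_1$.

Suppose $F=G$. If $w=cv$, then (8) says that multiplication by $c$ belongs to $D$. If $v$ and $w$ are independent, then $G(v,w)$ is conull in $\mathbb R^n\times\mathbb R^n$. In that case (8) makes $p$ essentially constant, so $D$ contains all translations. Either way, $w\in Dv$.

Suppose $F=\mathrm{Stab}(q)$ with $0\ne q\in\Pi$. Neither $v$ nor $w$ lies in $\mathbb Rq$. Hence $w=cv+q'$ with $c\ne0$ and $q'\in\mathbb Rq$. Now (8) reads $p(hv)=p(c\,hv+q')$ for almost every $h\in F$. The orbit $Fv=\mathbb R^n\setminus\mathbb Rq$ is conull. So $x\mapsto cx+q'$ belongs to $D$, and again $w\in Dv$.

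### Step 4. The possible groups $D$

The translations in $D$ form a closed $\Gamma$-invariant subgroup $\Lambda<\mathbb R^n$. Its identity component and its span are $\Gamma$-invariant subspaces. By Borel density, $\Gamma$ acts irreducibly, so there are three cases.

* If $\Lambda=\mathbb R^n$, then $p$ is essentially constant.
* If $\Lambda=0$, then $D$ embeds in $\mathbb R^\times$ and is abelian. If it is nontrivial, it has a unique common fixed point. That point is fixed by $\Gamma$, so it is $0$. Thus $D$ is a closed group of scalars.
* If $\Lambda$ is a lattice, then the linear parts of elements of $D$ preserve it, so they equal $\pm1$. Either $D=\Lambda$, or $D$ is generated by $\Lambda$ and a map $x\mapsto q-x$. In the latter case $\gamma q-q\in\Lambda$ for all $\gamma$, because $\Gamma$ normalizes $D$.

In each case $\mathbb R^n/D$ is a standard Borel space. The map $p$ agrees almost everywhere with a $D$-invariant map [20, Appendix B], so it descends to $\mathbb R^n/D$. By (5), the descended map is injective on a conull set. Thus $p$ is the factor $\mathbb R^n\to\mathbb R^n/D$. ∎

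## 6. Proof of Theorem B

A factor of $G/H$ is also a factor of $G/\mathrm{SL}_{n-k}(\mathbb R)$, so we may take $H=\mathrm{SL}_{n-k}(\mathbb R)$. Write $\mathbb R^n=V'\oplus V''$, where $H=\mathrm{SL}(V')$ fixes $V''$ pointwise.

Let $r$ be the largest even integer not exceeding $n-3k$, and let $L'=\mathrm{SL}_r(\mathbb R)<H$ be a standard block. The assumption on $n$ gives $(n-k)/r<19/17$, and therefore
$$\dim H-\dim L'=(n-k)^2-r^2<r^2/4.\tag{10}$$

Given a factor $p:G/H\to Y$, embed the induced $G$-space $G\times_\Gamma Y$ in a compact metrizable $G$-space $\mathcal Z$ [20, Theorem 2.1.19]. The formula
$$\Phi(g\Gamma)=[g,p(g^{-1}H)]$$
defines an $H$-equivariant section of $G\times_\Gamma Y\to X$ over an $H$-invariant conull set. Let $\eta$ be the image of Haar measure under $\Phi$, and let $J\supset H$ be its stabilizer in $G$, a closed subgroup. We show that $p$ is the factor $G/J$.

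### Step 1. An ergodic theorem for all conjugates of $L'$

Let $a_T\in L'$ be diagonal, with $r/2$ entries $T$ and $r/2$ entries $T^{-1}$. Let $\mu_T$ be the law of $k_1a_Tk_2l$, where the three random elements are independent, the $k_i$ are uniform in $\mathrm{SO}(r)$, and $l$ has a fixed density in $C_c(L')$.

We claim that for almost every $x$ and **every** $h\in H$,
$$\int\delta_{h^{-1}lh\,\Phi(x)}\,d\mu_T(l)\longrightarrow\eta\qquad(T=2^i\to\infty).\tag{11}$$

Fix $\phi\in C(\mathcal Z)$ with $\int\phi\,d\eta=0$, and put
$$I_T(h,x)=\int\phi(\Phi(lhx))\,d\mu_T(l).$$
Temperedness passes to closed subgroups. By [6], the matrix coefficients of $\mathrm{SO}(r)$-fixed unit vectors in a tempered representation of $L'$ are bounded by the Harish-Chandra function $\Xi_{L'}$. Applied to the tensor square of $L^2_0(X)$, this gives
$$\|I_T(h,\cdot)\|_2^2\ll\Xi_{L'}(a_T)\ll_\varepsilon T^{-r^2/4+\varepsilon},\tag{12}$$
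uniformly in $h$.

Write $\mathfrak h=\mathfrak l'\oplus\mathfrak m$, where $\mathfrak m$ is a sum of standard, dual and trivial $L'$-modules. Then $\|\mathrm{Ad}(l)|_{\mathfrak m}\|\ll T$ on the support of $\mu_T$. Using local product coordinates, cover a given compact subset of $H$ by $O(T^{\dim\mathfrak m+\varepsilon\dim H})$ sets of the form
$$\{l_0\exp(\xi)h_\iota:\ l_0\in L',\ \|l_0-I\|\le T^{-\varepsilon},\ \ \xi\in\mathfrak m,\ \|\xi\|\le T^{-1-\varepsilon}\}.$$

On each of these sets, $I_T(h,x)=I_T(h_\iota,x)+o(1)$ uniformly. Indeed, moving $\exp\xi$ to the left of $ll_0$ produces an element within $O(T^{-\varepsilon})$ of the identity, which changes $\phi$ by $o(1)$. Also, right translation by $l_0$ changes $\mu_T$ by $o(1)$ in total variation.

For small $\varepsilon$, (10) and (12) show that $\sum_\iota\|I_T(h_\iota,\cdot)\|_2^2$ is summable over $T=2^i$. Hence, for almost every $x$, we have $I_T(h,x)\to0$ locally uniformly in $h$. Separability of $C(\mathcal Z)$ and $H$-invariance of $\eta$ now give (11).

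### Step 2. Two points of one fibre

Suppose $p(g_1^{-1}H)=p(g_2^{-1}H)$, where both points $x_i=g_i\Gamma$ satisfy (11). Put $s=g_2g_1^{-1}$, so that $\Phi(x_2)=s\Phi(x_1)$.

The space $V'\cap s^{-1}V'$ has dimension at least $n-2k$. It meets $V''+s^{-1}V''$ in dimension at most $k$. We can therefore write $\mathbb R^n=E\oplus E'$ with
$$\dim E=r,\qquad E\subset V'\cap s^{-1}V',\qquad E'\supset V''+s^{-1}V''.$$
Choose $h_1\in H$ taking a basis of $E$ to the standard basis of the block $L'$, and taking $E'$ to the standard complement. Choose $h_2\in H$ doing the same for the $s$-image of this basis and for $sE'$.

Then $h_2sh_1^{-1}$ centralizes $L'$. So for all $l\in L'$,
$$h_2^{-1}lh_2\Phi(x_2)=s\,h_1^{-1}lh_1\Phi(x_1).$$
By (11), $\eta=s_*\eta$. Thus $g_1^{-1}J=g_2^{-1}J$.

Conversely, let $s\in J$. Since $\eta$ is carried by the section $\Phi$, we have $s\Phi(x)=\Phi(sx)$ almost everywhere. Hence $p$ descends to $G/J$. We have just shown that the descended map is essentially injective, which proves the first assertion.

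### Step 3. The division algebra lattices

Here the spectral hypothesis follows from standard results on automorphic forms. The lattice is cocompact, so $L_0^2(X)$ is a sum of irreducible representations. Each occurs in the restriction of the real component of an infinite-dimensional automorphic representation of $\mathcal D^\times$ [8, Ch. 4].

The algebra $\mathcal D$ splits over $\mathbb R$. By the Jacquet–Langlands correspondence [3], that real component also belongs to an infinite-dimensional discrete automorphic representation of $\mathrm{GL}_n$. Since $n$ is prime, the latter is cuspidal [12]. Its real component is therefore unitary and generic. By the classification in [18], it is induced from discrete series twisted by real exponents in $(-\frac12,\frac12)$.

Consequently, its $\mathrm{SO}(n)$-finite matrix coefficients at $a=\mathrm{diag}(e^{t_i})$ are
$$O\Big(\Xi_G(a)\exp\big(\tfrac12\textstyle\sum_i|t_i|\big)\Big).$$
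Put $\Delta=\sum_{i<j}|t_i-t_j|$. Then $\sum_i|t_i|\le2\Delta/n$ and $\Xi_G(a)\ll_\varepsilon e^{-(1/2-\varepsilon)\Delta}$. The Haar density in Cartan coordinates is $O(e^\Delta)$. (For these standard estimates see [10].) So the coefficients lie in $L^4(G)$ when $n\ge5$.

The tensor product of any two constituents thus has a dense set of square-integrable coefficients, and is tempered [6]. ∎

## 7. Proof of Proposition C

The construction is a measurable version of ping-pong. Let $s$ be the rotation matrix of angle $\pi/4$ in the upper left $\mathrm{SL}_2(\mathbb R)$. In the hyperbolic plane $g\,\mathrm{SL}_2(\mathbb R)/\mathrm{SO}(2)$, the cosets $gA$ and $gsA$ project to perpendicular geodesics.

Fix $R$ so large that piecewise geodesics with right-angle turns, whose inner sides have length at least $R$, are uniform quasi-geodesics [5, Ch. III.H]. We also require that such a path cannot close up if all its sides have length at least $R$.

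For almost every $x\in\Gamma\backslash G$, the $A$-orbits of $x$ and $xs$ are nonperiodic and distinct. Indeed, failure at $x=\Gamma g$ confines $g^{-1}\gamma g$ to one of finitely many curves, for some noncentral $\gamma\in\Gamma$. This is a null condition on $g$.

Take a small compact hypersurface disc $\Sigma$ through such an $x$, with both $\Sigma$ and $\Sigma s$ transverse to the $A$-flow. If it is small enough, these two discs are disjoint, and successive visits of any $A$-orbit to their union are at least $R$ apart.

For a Borel set $\Sigma'\subset\Sigma$, let $\sim$ be the equivalence relation on $G/A$ generated by
$$gA\sim gsA\qquad\text{whenever }\Gamma g\in\Sigma'.$$
It is a $\Gamma$-invariant countable Borel relation. A chain of these moves without backtracking traces a piecewise geodesic as above. From a given starting point there are only finitely many chains of bounded length. So each class meets each compact subset of $G/A$ in a finite set.

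Fix a compact exhaustion and a Borel linear order on $G/A$. Select from each class its least point in the first compact set that it meets. This is a Borel selector, so $(G/A)/\!\sim$ is a $\Gamma$-factor with countable fibres.

Since the paths do not close up, for $\Gamma g\in\Sigma$ we have $gA\sim gsA$ exactly when $\Gamma g\in\Sigma'$. On the lift of $\Sigma$ to $G$, both $g\mapsto gA$ and $g\mapsto gsA$ are local diffeomorphisms. The factor therefore determines $\Sigma'$ modulo null sets, and we obtain continuum many factors.

Suppose that $\Sigma'$ has positive measure and that its factor is $G/J$. Then $s\in J$. Since the fibres are countable, $A$ is the identity component of $J$, so $s$ normalizes $A$. This is false, and the proposition follows. ∎
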